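\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\def\ve{\varepsilon}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\K{\mathcal K}

\begin{document}
\setcounter{section}{-1}
\title{Decoupling, spaces of lattices and the divisor problem\\ in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a weighted twelfth moment inequality on the space of affine lattices by iterating decoupling for the twisted cubic. In the Bombieri--Iwaniec--Mozzochi method it replaces the first spacing problem and makes the second one trivial. As a consequence, the asymptotic formulas of the divisor and circle problems hold in every interval $[x,x+x^{3/10+\ve}]$. Likewise, the number of integer points within $\delta$ of a curved $C^3$ arc of length $N$ has the expected asymptotics for all $\delta\ge N^{-2/5+\ve}$.
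\end{abstract}

\section{Introduction}

Let $d(n)$ be the number of divisors of $n$, let $r(n)$ be the number of its representations as a sum of two squares, and put
$$
\Delta(x)=\sum_{n\le x}d(n)-x(\log x+2\gamma_0-1),\qquad P(x)=\sum_{n\le x}r(n)-\pi x,
$$
where $\gamma_0$ is Euler's constant. Our goal is the following estimate, proved in \S4.

\medskip\noindent
{\bf Theorem 6.} {\sl For $1\le y\le x$,
$$
|\Delta(x+y)-\Delta(x)|+|P(x+y)-P(x)|\ll x^{\frac14+\ve}y^{\frac16}.\eqno{(0.1)}
$$
In particular, if $x\to\infty$ and $x^{\frac3{10}+\ve}\le y\le x$, then}
$$
\sum_{x<n\le x+y}d(n)\sim y\log x,\qquad \sum_{x<n\le x+y}r(n)\sim\pi y.\eqno{(0.2)}
$$

Jutila \cite{J} conjectured the bound $x^\ve y^{1/2}$ for the increments of $\Delta$. Ivi\'c and Zhai \cite{I-Z} obtained $x^{1/4+\ve}y^{1/4}$, which is nontrivial for $y>x^{1/3}$. As far as we know, the shortest intervals for which (0.2) was available came from bounds on $\Delta$ and $P$ themselves. Iwaniec and Mozzochi \cite{I-M}, Huxley \cite{H1}, Li and Yang \cite{L-Y} and, for the circle, Cen, Gao, Zhang and Zhang \cite{C-G-Z-Z} reached the exponents
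$$
\frac7{22}=0.31818\ldots,\qquad \frac{131}{416}=0.31490\ldots,\qquad 0.31448\ldots,\qquad \frac{209}{670}=0.31194\ldots
$$
Only the last is below $\frac5{16}$, which had long been regarded as the limit of the method of Bombieri and Iwaniec \cite{B-I}.

Behind Theorem 6 is a statement about general curves.

\medskip\noindent
{\bf Theorem 5.} {\sl Let $I$ be an interval of length $O(N)$, and let $f\in C^3(I)$ be real with $|f''|\asymp N^{-1}$ and $f'''\ll N^{-2}$. Then, for $\beta\in\R$ and $0<\delta\le1$,}
$$
\#\{n\in I\cap\Z: f(n)\in[\beta,\beta+\delta)+\Z\}=\delta|I|+O\big(N^{\frac35+\ve}+\delta^{\frac16}N^{\frac23+\ve}\big).\eqno{(0.3)}
$$

The count is therefore always $O(\delta N+N^{3/5+\ve})$. When $|I|\asymp N$, (0.3) is an asymptotic formula as soon as $\delta\ge N^{-2/5+\ve}$. The exponent $\frac35$ is the one Swinnerton-Dyer \cite{SD} found for points lying exactly on the curve. His argument has been adapted to give upper bounds in very narrow strips (see \cite{H-T}, \cite{H}). Theorem 5 gives equidistribution down to the same threshold.

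\medskip
We now describe the argument. One has to estimate double sums $\sum_{h\asymp H}\sum_ne(hf(n))$. Poisson summation in $n$ gives a sum over $\Z^2$ whose phase is homogeneous of degree one, and we cut this sum into thin sectors. After a linear change of variables, each piece has the form
$$
\sum_{k\in\Lambda}\chi(k)\,w(k)\,e\big(Bk_1^2/k_2\big),\eqno{(0.4)}
$$
where $\Lambda$ is a lattice and $\chi$ is a character of $\Lambda$. The first spacing problem asks for moments of (0.4). The second asks how often two sectors give nearly the same pair $(\Lambda,\chi)$. Bourgain \cite{B} brought decoupling to the first spacing problem for the zeta function, and \cite{B-W}, \cite{L-Y}, \cite{C-G-Z-Z} did so for double sums. In these works the moments are taken in fixed coordinates.

We integrate instead over the whole homogeneous space of pairs $(\Lambda,\chi)$. A subsector of (0.4) is a sum of the same kind, so decoupling for the twisted cubic can be repeated at every scale. This gives a twelfth moment. At this exponent the final bound no longer depends on the width of the sectors, and we may take them so wide that the second spacing problem is trivial.

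The plain twelfth moment is too large, because of parabolas that carry many lattice points. We therefore prove a weighted inequality (Theorem 1). Along the given curve, the weight counts integer points close to that curve. This is the quantity being estimated, and a bootstrap completes the proof.

Several ideas are borrowed. Elkies and McMullen \cite{E-M} related parabolas to the space of affine lattices. Iterating decoupling over small steps to absorb a nonlinearity comes from \cite{P-S} and \cite{B-H-S}. The weights are a form of the refined decoupling of \cite{G-I-O-W} (for curves, see \cite{C-L-P-Y}). Applying a critical mean value at well separated points is Vinogradov's method, as used in \cite{HB}.

The decoupling inequality is proved in \S1 and put into discrete form in \S2. Exponential sums are treated in \S3, and Theorems 5 and 6 in \S4. We do not improve the bound of \cite{C-G-Z-Z} for $P(x)$ itself; the reason is explained in \S5.

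\section{A decoupling inequality on the space of lattices}

Write $e(t)=e^{2\pi it}$. For $k=(k_1,k_2)$ with $k_2>0$, put
$$
\sigma=k_1/k_2,\qquad \Phi(k)=k_1^2/k_2=k_2\sigma^2,\qquad \K(C)=\{k:|\sigma|\le C,\ C^{-1}\le k_2\le C\}.
$$
We consider pairs $z=(\Lambda,\chi)$, with $\Lambda\subset\R^2$ a lattice and $\chi$ a character of $\Lambda$. Such a pair determines a translate of the dual lattice $\Lambda^*$, namely
$$
z^\sharp=\{p\in\R^2: e(p\cdot k)=\chi(k)\text{ for all }k\in\Lambda\}.
$$
Fix $M\ge1$. The \emph{content} of a nonzero $k\in\Lambda$ is the largest integer $q$ with $k\in q\Lambda$. For $F$ compactly supported in $\{k_2>0\}$, define
$$
\Theta F(z)=\sum_{k\in\Lambda,\ \text{content}(k)\le M}\chi(k)F(k).
$$

The pairs $\gamma=(g,\alpha)$, with $g\in GL_2^+(\R)$ and $\alpha\in\R^2$, form a group. It acts on the right on real phases $\phi$ and on functions $F$ by
$$
(\phi|\gamma)(k)=\phi(gk)+\alpha\cdot k,\qquad (F|\gamma)(k)=e(\alpha\cdot k)F(gk).
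$$
It acts on the left on pairs by $\gamma z=(g\Lambda,\chi')$, where $\chi'(gk)=\chi(k)e(\alpha\cdot k)$. Thus
$$
\Theta F(\gamma z)=\Theta(F|\gamma)(z),\qquad (\gamma z)^\sharp=(g^{T})^{-1}(z^\sharp+\alpha).\eqno{(1.1)}
$$
Let $Z_M$ be the space of pairs for which $\Lambda$ has covolume $1/M$. It has a probability measure $dz$ invariant under all $\gamma$ with $\det g=1$: take the invariant measure on lattices, and Haar measure on the characters of each lattice. By Parseval's identity and Siegel's mean value formula,
$$
\int_{Z_M}|\Theta F|^2\,dz\le M\int_{\R^2}|F|^2.\eqno{(1.2)}
$$

We will use two elementary facts, in which $C$ is any fixed constant.
\begin{description}
\item[(1.3)] Let $\Lambda$ have covolume $1/M'$, and suppose that the vectors of $\Lambda\cap\K(C)$ are not all parallel. Then there are $O(M')$ of them, and every nonzero vector of $\Lambda$ has length $\gg1/M'$. Since $\Lambda^*$ is a rotation of $M'\Lambda$, its points are $\gg1$ apart.
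\item[(1.4)] If $z\in Z_M$ and $F$ is supported in $\K(C)$, then $\Theta F(z)$ has $O(M)$ nonzero terms. If it has any, the points of $\Lambda^*$ are $\gg1$ apart. Indeed, $\Lambda$ then has a primitive vector $k$ with $1/M\ll|k|\ll1$, and every $k'\in\Lambda$ not parallel to $k$ satisfies $|k||k'|\ge1/M$.
\end{description}

Fix $B\ge1$. For $\tau\in\R$ and $l>0$, let $R(\tau,l)=(g,\alpha)$ be given by
$$
gk=\big(l(k_1-\tau k_2),\,k_2\big),\qquad \alpha=B(2\tau,-\tau^2).
$$
This map sends $\sigma$ to $l(\sigma-\tau)$, and
$$
(Bl^{-2}\Phi)|R(\tau,l)=B\Phi.\eqno{(1.5)}
$$

Fix positive integers $C_0,n_0,s$. Let $J$ be a large integer and $L=J^n$, and assume
$$
L,M\le J^{n_0},\qquad B_0:=B/L^2\ge J^{10}.\eqno{(1.6)}
$$
We write $U\lessapprox V$ for $U\ll J^CV$ with an \emph{absolute} exponent $C$. The implied constant may depend on $C_0,n_0,s$.

Choose a nonnegative $\psi\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. Choose $v\in C_c^\infty(\frac1{2C_0},2C_0)$ equal to $1$ on $[C_0^{-1},C_0]$. For integers $-C_0L\le\theta<(C_0+1)L$, put
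$$
F_\theta=\psi(L\sigma-\theta)v(k_2)e(B\Phi),\qquad G_\theta=\Theta F_\theta,\qquad G=\sum_\theta G_\theta,\qquad R_\theta=R(\theta/L,L).
$$
Then $\sum_\theta F_\theta=e(B\Phi)$ on $\K(C_0)$. Finally, let
$$
G_\theta^*(z)=\sup_w\big|\Theta\big(w\,e(B_0\Phi)\big)(R_\theta z)\big|,\qquad W=1+\sum_\theta (G_\theta^*)^2.
$$
The supremum is over smooth $w$ supported in $\K(4C_0)$ with $|\partial^aw|\le J^{4|a|}$ for $|a|\le s$.

\begin{theorem}
Under the assumption {\rm(1.6)},
$$
\int_{Z_M}|G|^{12}\,W^{-5}\,dz\lessapprox M.\eqno{(1.7)}
$$
\end{theorem}

\noindent{\bf Remarks.}
\begin{description}
\item[(1.8)] The weight $W$ is a square function. On the set where $W\lessapprox M$, (1.7) gives square root cancellation in $L^{12}$.
\item[(1.9)] The analytic input is the decoupling theorem of \cite{B-D-G} for the twisted cubic (see \cite{G-L-Y-Z} for this form). Consider boundedly overlapping intervals $\iota$ of length $O(1/J)$ in a bounded part of $\R$. Let $f_\iota$ have Fourier support within $O(J^{-3})$ of $\{(\sigma,\sigma^2,\sigma^3):\sigma\in\iota\}$. Then
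$$
\Big\|\sum_\iota f_\iota\Big\|_{L^{12}(\R^3)}\ll_\ve J^\ve\Big(\sum_\iota\|f_\iota\|_{L^{12}(\R^3)}^2\Big)^{1/2}.
$$
\end{description}

\noindent{\bf Proof of Theorem 1.}

Split $v$ into the $O(J^3)$ pieces $v(k_2)\psi(J^3k_2-l)$, $l\in\Z$. At the cost of a factor $J^{O(1)}$ we may replace $v$ by one piece, which does not change $W$. So we assume that $v$ is supported within $J^{-3}$ of a point $\kappa\asymp1$, and that $v^{(a)}\ll_aJ^{3a}$.

For $0\le i\le n$, a \emph{block of level $i$} is a set of indices $I=\{\theta_I,\dots,\theta_I+J^i-1\}$ with $J^i\mid\theta_I$. Put
$$
G_I=\sum_{\theta\in I}G_\theta,\qquad R_I=R(\theta_I/L,\,L/J^i),\qquad B_I=J^{2i}B_0.
$$
By (1.5), for $\theta\in I$ we have $F_\theta=F_\theta^I|R_I$, where
$$
F_\theta^I=\psi(J^i\sigma-\theta+\theta_I)\,v(k_2)\,e(B_I\Phi).
$$
In particular $G_\theta(z)=\Theta F^0(R_\theta z)$, with $F^0=\psi(\sigma)v(k_2)e(B_0\Phi)$.

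\medskip\noindent
{\it Deformations.} Fix a block $I$ of level $i\ge1$. For $u\in\R^3$ with $|u|\le J^4$, let
$$
g_uk=\Big(e^{u_2/(3B_I)}k_1,\ e^{-u_2/(3B_I)}\big(k_2-u_3k_1/B_I\big)\Big),\qquad T_u=\big(g_u,(u_1,0)\big),\qquad S_u=R_I^{-1}T_uR_I.
$$
Since $\det g_u=1$, the map $S_u$ preserves $Z_M$ and its measure. From $\Phi(g_uk)=e^{u_2/B_I}\Phi(k)/(1-u_3\sigma/B_I)$ we get
$$
(B_I\Phi)|T_u=B_I\Phi+k_2(u_1\sigma+u_2\sigma^2+u_3\sigma^3)+E(u,k).\eqno{(1.10)}
$$
On any fixed $\K(C)$ we have $E\ll J^8/B_I$ and $\nabla_uE\ll J^4/B_I$, and $\partial_u^aE\ll B_I^{1-|a|}$ for $|a|\ge2$. Write $R_Iz=(\Lambda_I,\chi_I)$. By (1.1),
$$
G_\theta(S_uz)=\sum_{k\in\Lambda_I,\ \text{content}(k)\le M}\chi_I(k)e\big(B_I\Phi(k)\big)\,b_\theta(u,k)\,e\big(k_2(u_1\sigma+u_2\sigma^2+u_3\sigma^3)\big).\eqno{(1.11)}
$$
Here $b_\theta(u,k)$ is $e(E(u,k))$ times the amplitude of $F_\theta^I$ at $g_uk$. As $B_I\ge J^{2i+10}$, we have $\partial_u^ab_\theta\ll_aJ^{-5|a|}$ for $|u|\le J^4$. Moreover $b_\theta(\cdot,k)$ vanishes on this ball unless
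$$
\sigma=J^{-i}\big(\theta-\theta_I+O(1)\big),\qquad k_2=\kappa+O(J^{-3}).
$$
By (1.4), only $O(M)$ pairs $(\theta,k)$ contribute.

Let $I'$ run over the $J$ blocks of level $i-1$ in $I$. Replace each $b_\theta$ by its Taylor polynomial at $u=0$, of large fixed degree. For any prescribed $n_1$ this gives
$$
G_{I'}(S_uz)=f_{I'}(u)+O(J^{-n_1})\qquad(|u|\le J^4).\eqno{(1.12)}
$$
Each $f_{I'}$ is a finite sum of polynomials times exponentials, and $f_{I'}\ll M(1+|u|)^{O(1)}$ on $\R^3$. Its frequencies lie within $O(J^{-3})$ of $\kappa(\sigma,\sigma^2,\sigma^3)$, with $\sigma$ in an interval of length $O(1/J)$. These intervals overlap boundedly as $I'$ varies.

\medskip\noindent
{\it Weights.} For $\theta\in I$ and $|u|\le J^4$, write $R_\theta S_uR_\theta^{-1}=(g,\alpha)$. We claim that
$$
\|g-1\|\ll J^4/B_0,\qquad |\alpha|\ll J^4.\eqno{(1.13)}
$$
We have $g=Ag_uA^{-1}$, where $Ak=(J^ik_1-(\theta-\theta_I)k_2,\,k_2)$. Since $\|A\|\ll J^i$ and $\|A^{-1}\|\ll1$, the first bound follows. By (1.5) and (1.10),
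$$
B_0\big(\Phi(gk)-\Phi(k)\big)+\alpha\cdot k=\big((B_I\Phi)|T_u-B_I\Phi\big)(A^{-1}k)\ll J^4\qquad\text{on }\K(2).
$$
The first term on the left is $O(J^4)$, and the second bound follows.

Let $\mathcal U$ consist of the elements $(g,\alpha)$ of determinant one that satisfy (1.13), with suitable fixed constants, together with their inverses. Define
$$
W_\theta^{(m)}(z)=L^{-1}+\sup_{\gamma\in\mathcal U^m}|\Theta F^0(\gamma R_\theta z)|^2,\qquad W_I=\sum_{\theta\in I}W_\theta^{(2i)}\quad(I\text{ of level }i),
$$
where $\mathcal U^0$ contains only the identity. By the claim,
$$
W_\theta^{(m)}(S_uz)\le W_\theta^{(m+1)}(z)\le W_\theta^{(m+2)}(S_uz)\qquad(|u|\le J^4).\eqno{(1.14)}
$$
Elements $\gamma\in\mathcal U^{2n}$ still satisfy (1.13), with constants depending on $n_0$. For such $\gamma$ we have $F^0|\gamma=w\,e(B_0\Phi)$, where $w$ is supported in $\K(4C_0)$ and $\partial^aw\ll J^{4|a|}$. Hence $W_I\ll W$ for every block $I$.

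\medskip\noindent
{\it Iteration.} Put $\mathcal E_I=\int_{Z_M}|G_I|^{12}W_I^{-5}dz$. We show that
$$
\mathcal E_I\ll J^{1/n_0}\sum_{I'\subset I}\mathcal E_{I'}+L^{-1}.\eqno{(1.15)}
$$
Let $\varphi$ be a Schwartz function on $\R^3$ with $|\varphi|\ge1$ on the unit ball and $\widehat\varphi$ supported in the unit ball. Fix $z$, and put $\omega_{I'}=\sum_{\theta\in I'}W_\theta^{(2i-1)}(z)$ and $\omega=\sum_{I'}\omega_{I'}$. Apply (1.9) to the functions $f_{I'}(u)\varphi(u/J^3)$. Then use H\"older's inequality in the form $(\sum a_{I'})^6\le\omega^5\sum a_{I'}^6\omega_{I'}^{-5}$. The result is
$$
\omega^{-5}\int_{|u|\le J^3}\Big|\sum_{I'}f_{I'}\Big|^{12}du\ll J^{1/n_0}\sum_{I'}\omega_{I'}^{-5}\int_{\R^3}|f_{I'}(u)\varphi(u/J^3)|^{12}du.
$$
All weights are at least $J^{-n_0}$. So the region $|u|>J^4$ and the errors in (1.12) are negligible when $n_1$ is large. By (1.14), we have $\omega\le W_I(S_uz)$ and $\omega_{I'}\ge W_{I'}(S_uz)$. Therefore
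$$
\int_{|u|\le J^3}\big(|G_I|^{12}W_I^{-5}\big)(S_uz)\,du\ll J^{1/n_0}\sum_{I'}\int_{|u|\le J^4}\big(|G_{I'}|^{12}W_{I'}^{-5}\big)(S_uz)\,|\varphi(u/J^3)|^{12}du+L^{-1}.
$$
Integrating in $z$ gives (1.15), because each $S_u$ preserves the measure.

At level $0$ we have $W_\theta^{(0)}\ge|G_\theta|^2$, so $\mathcal E_{\{\theta\}}\le\int|G_\theta|^2$. By (1.2), these integrals sum to $O(M)$. Applying (1.15) $n\le n_0$ times gives $\mathcal E_I\ll JM$ for blocks of level $n$. The function $G$ is the sum of $2C_0+1$ such $G_I$, and $W_I\ll W$. This proves (1.7).\qed

\section{A mean value theorem}

We now sample $G$ at separated points and interpret the weight geometrically. For $p\in\R^2$ write
$$
B\Phi(k)+p\cdot k=k_2\big(B(\sigma-\sigma_p)^2+\mu(p)\big),\qquad \sigma_p=-\frac{p_1}{2B},\qquad \mu(p)=p_2-\frac{p_1^2}{4B}.
$$
For $z=(\Lambda,\chi)$, let $\Pi_C(z)$ be the number of ordered pairs of parallel vectors in $\Lambda\cap\K(C)$, equal vectors included. Let
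$$
\mathcal N_C(z,D)=\#\{p\in z^\sharp:|\sigma_p|\le C,\ |\mu(p)|\le D\}.
$$
This is the number of points of $z^\sharp$ close to an arc of the parabola $\mu=0$.

\begin{theorem}
Let $B$ be large and $1\le M\le B^2$, and let $z_j=(\Lambda_j,\chi_j)$ be $O(B)$ points of $Z_M$. Assume that for each $j$ there are $O(1)$ pairs $(j',g)$, $g\in SL_2(\R)$, with
$$
g\Lambda_j=\Lambda_{j'},\qquad |g_{11}-1|,\ |g_{22}-1|,\ |g_{21}|\le\frac{10}B,\qquad |g_{12}|\le10.\eqno{(2.1)}
$$
Let the functions $w_j$ be supported in a fixed $\K(C)$, with $\|w_j\|_{C^3}\ll1$. Then
$$
\sum_j\big|\Theta\big(w_j\,e(B\Phi)\big)(z_j)\big|\ll B^{\frac23+\ve}M^{\frac16}Q^{\frac5{12}},\eqno{(2.2)}
$$
where, with $C_1$ depending only on $C$,
$$
Q=BM+\sum_j\Pi_{C_1}(z_j)+\frac{M^2}B\,\sup_{D\ge1}\frac1D\sum_j\mathcal N_{C_1}(z_j,D).
$$
\end{theorem}

\begin{proof}
Take $\ve$ small and $J=\lceil B^\ve\rceil$. It suffices to prove (2.2) with $J^{O(1)}$ in place of $B^\ve$. If $M\le J^{30}$, this follows from (1.4). Otherwise, let $L$ be the largest power of $J$ with
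$$
L\le J^{-5}\min(M,B^{1/2}).
$$
Then $L\ge J^{20}$, and (1.6) holds with $n_0=\lceil2/\ve\rceil$. We take $s=n_0+26$, and $C_0$ large in terms of $C$.

\medskip\noindent
{\it The weight.} We first show that, for all $z\in Z_M$,
$$
W(z)\lessapprox M+\Pi_{4C_0}(z)+\frac{M^2}B\,\mathcal N_{4C_0}(z,J^{17}).\eqno{(2.3)}
$$
The lattice of $R_\theta z$ has covolume $1/M_0$, where $M_0=M/L$. Suppose that all its vectors in $\K(4C_0)$ are parallel. Then $(G_\theta^*)^2$ is at most the number of pairs of them. A given pair occurs for $O(1)$ values of $\theta$, so these $\theta$ contribute $O(\Pi_{4C_0}(z))$.

For the other $\theta$ we can use (1.3). If $M\le B^{1/2}$, then $G_\theta^*\ll M_0\le J^6$, and (2.3) follows because $L\le M$.

If $M>B^{1/2}$, then $B_0\le J^{12}$ and $M_0^2\le J^{12}M^2/B$. By (1.3), the vectors in $\K(4C_0)$ have content $O(M_0)$, so the restriction on the content is void. Poisson summation gives
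$$
\Theta\big(w\,e(B_0\Phi)\big)(R_\theta z)=M_0\sum_{p'\in(R_\theta z)^\sharp}\int w(k)\,e\big(B_0\Phi(k)+p'\cdot k\big)\,dk.
$$
The integral is $\ll\min\{1,(J^{12}/|p'|)^s\}$, and the points $p'$ are $\gg1$ apart. Those with $|p'|>J^{13}$ contribute $O(MJ^{26-s})=O(1)$. There are $O(J^{26})$ others. Hence
$$
G_\theta^*(z)^2\lessapprox 1+\frac{M^2}B\,\#\{p'\in(R_\theta z)^\sharp:|p'|\le J^{13}\}.
$$
Let $p\in z^\sharp$ correspond to $p'$ under (1.1). By (1.5),
$$
L\sigma_p-\theta=-\frac{p_1'}{2B_0},\qquad \mu(p)=p_2'-\frac{p_1'^2}{4B_0}.
$$
So $|p'|\le J^{13}$ implies $|L\sigma_p-\theta|\le J^3$ and $|\mu(p)|\le J^{17}$. Summing over $\theta$ proves (2.3).

\medskip\noindent
{\it Local constancy.} Let $\mathcal B$ be the set of elements
$$
b=R(\tau,1)\,(g',0),\qquad |\tau|\le1,\qquad g'=\begin{pmatrix}a&0\\c&1/a\end{pmatrix},\qquad |a-1|,|c|\le\frac1B.
$$
Their matrix parts fill a subset of $SL_2(\R)$ of Haar measure $\asymp B^{-2}$. Let $db$ be the corresponding probability measure on $\mathcal B$.

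We have $(B\Phi)|b=B\Phi\circ g'$, and $B(\Phi\circ g'-\Phi)$ is bounded in $C^3(\K(C))$. Hence $w_je(B\Phi)=(w_{j,b}\,e(B\Phi))|b$, where $w_{j,b}$ is supported in $\K(C_0)$ and bounded in $C^3$. By Fourier inversion,
$$
\Theta\big(w_je(B\Phi)\big)(z_j)=\int_{\R^2}\widehat{w_{j,b}}(\alpha)\,G\big((1,\alpha)bz_j\big)\,d\alpha,\qquad \widehat{w_{j,b}}(\alpha)\ll(1+|\alpha|)^{-3}.
$$
Since $G\ll M$, the range $|\alpha|>B$ contributes $O(M/B)$. Define a measure $\nu$ on $Z_M$ by
$$
\int\Psi\,d\nu=\sum_j\int_{\mathcal B}\int_{|\alpha|\le B}\Psi\big((1,\alpha)bz_j\big)(1+|\alpha|)^{-3}\,d\alpha\,db.
$$
Its mass is $O(B)$. By H\"older's inequality, the left side of (2.2) is
$$
\ll M+\int|G|\,d\nu\ll M+B^{\frac12}\Big(\int|G|^{12}W^{-5}d\nu\Big)^{\frac1{12}}\Big(\int W\,d\nu\Big)^{\frac5{12}}.\eqno{(2.4)}
$$

\noindent
{\it The two integrals.} If $bz_j$ and $b'z_{j'}$ have the same lattice, the matrix part of $b'^{-1}b$ satisfies (2.1). So each lattice $\Lambda$ arises from $O(1)$ pairs $(j,b)$. The characters of $\Lambda$ form the torus $\R^2/\Lambda^*$, of area $M$. Where $G\ne0$, (1.4) gives $\sum_{q\in\Lambda^*}(1+|\alpha+q|)^{-3}\ll1$. Therefore $d\nu\ll B^2M\,dz$ on the set $\{G\ne0\}$, and Theorem 1 gives
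$$
\int|G|^{12}W^{-5}d\nu\lessapprox B^2M^2.\eqno{(2.5)}
$$

Now let $z=(1,\alpha)bz_j$ with $|\alpha|\le B$. Clearly $\Pi_{4C_0}(z)\le\Pi_{C_1}(z_j)$ for a suitable $C_1$. Take a point counted by $\mathcal N_{4C_0}(z,J^{17})$ and follow it back to $z_j^\sharp$ through (1.1). It stays in a ball of radius $O(B)$, on which $\nabla\mu\ll1$. The translation by $\alpha$ changes $\mu$ by $O(|\alpha|)$. The element $R(\tau,1)$ preserves $\mu$ and shifts $\sigma_p$ by at most $1$. The matrix $g'$ moves the point by $O(1)$. Thus
$$
\mathcal N_{4C_0}(z,J^{17})\le\mathcal N_{C_1}\big(z_j,\,C_1J^{17}(1+|\alpha|)\big).
$$
With (2.3), this gives $\int W\,d\nu\lessapprox Q\log B$. Inserting this and (2.5) into (2.4) proves (2.2), since $M\le B^{13/12}M^{7/12}$.
\end{proof}

\section{Applications to exponential sums}

Let $T$ be large and $N\ll T^{1/2}$. Let $I$ be an interval of length $O(N)$, and let $f\in C^3(I)$ be real with
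$$
|f''|\asymp TN^{-3},\qquad f'''\ll TN^{-4}.\eqno{(3.1)}
$$
For $w$ supported in $[\frac12,2]$ with $\|w\|_{C^3}\ll1$, put
$$
S=\sum_hw(h/H)\sum_{n\in I}e\big(hf(n)\big).\eqno{(3.2)}
$$

\begin{theorem}
Let $1\le H\le NT^{-2/7}$. Assume {\rm(3.1)} and one of the following:
$$
{\rm(i)}\ \ N\asymp T^{1/2};\qquad\qquad{\rm(ii)}\ \ |f'''|\asymp TN^{-4}\ \text{ and }\ H\ge T^2N^{-5}.
$$
Let $A\ge1$ be such that
$$
\#\{n\in I\cap\Z:\|f(n)\|\le\delta\}\le A\delta N\qquad\text{for all }\delta\ge1/H,\eqno{(3.3)}
$$
where $\|\cdot\|$ is the distance to the nearest integer. Then
$$
S\ll A^{\frac5{12}}H^{\frac56}N^{\frac16}T^{\frac14+\ve}.\eqno{(3.4)}
$$
\end{theorem}

\begin{proof}
We may assume $f''>0$. Put
$$
X=\frac T{N^2}\gg1,\qquad \rho=\frac{HT}N,\qquad B=\rho^{1/3},\qquad \lambda=\frac XB,\qquad M=H^2\lambda.
$$
Then $T^{1/2}\ll\rho\le T^{5/7}$ and $M=B^5/T\le B^2$. Note that
$$
N\rho^{-\frac12}B^{\frac{13}{12}}M^{\frac7{12}}=H^{\frac56}N^{\frac16}T^{\frac14}.\eqno{(3.5)}
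$$

Let $\phi$ be the Legendre transform of $f$, defined by $\phi(f'(u))=uf'(u)-f(u)$. Its domain $I^*=f'(I)$ has length $O(X)$. We have $\phi''\asymp N/X$ and $\phi'''\ll N/X^2$, and in case (ii) $|\phi'''|\asymp N/X^2$. The van der Corput transformation \cite[Theorem 4.9]{T} gives, for $h\asymp H$,
$$
\sum_{n\in I}e\big(-hf(n)\big)=e(-\tfrac18)\sum_{m\in hI^*}\Big(\frac{\phi''(m/h)}h\Big)^{\frac12}e\big(h\phi(m/h)\big)+O\big(N\rho^{-\frac12}+\log T+\rho^{\frac25}\big).\eqno{(3.6)}
$$
The error is $O(T^{2/7})$. It is acceptable, since $T^{1/4}(N/H)^{1/6}\ge T^{25/84}$. After summing over $h$, the main term has $O(H^2X)=O(BM)$ terms, each of size $O(N\rho^{-1/2})$. By (3.5), this trivial estimate suffices if $M<1$. From now on $M\ge1$.

\medskip\noindent
{\it Sectors.} Put $\xi_j=j\lambda$, and insert the partition of unity $\psi((m/h-\xi_j)/\lambda)$. It has $O(B)$ relevant members. We make three simplifications and measure their cost in numbers of terms.
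\begin{itemize}
\item Discard the $O(1)$ sectors within a large constant multiple of $\lambda$ of the ends of $I^*$. This costs $O(M+H)$.
\item Replace $\phi''(m/h)$ by $\phi''(\xi_j)$. The relative error is $O(1/B)$, so this costs $O(M)$.
\item Discard the pairs with $\gcd(m,h)>M$. This costs $O(H^2X/M)=O(B)$.
\end{itemize}
These costs are acceptable, by (3.5) and because $N\rho^{-1/2}\ll T^{1/4}$.

Let $\phi_j$ be the quadratic Taylor polynomial of $\phi$ at $\xi_j$. Define
$$
\kappa_j=\Big(\frac{X\phi''(\xi_j)}{2N}\Big)^{\frac13}\asymp1,\qquad k=g_j(m,h)=\Big(\frac{\kappa_j(m-\xi_jh)}{H\lambda},\ \frac h{\kappa_jH}\Big),\qquad \Lambda_j=g_j\Z^2.
$$
The lattice $\Lambda_j$ has covolume $1/M$, and
$$
h\phi_j(m/h)=h\phi(\xi_j)+\phi'(\xi_j)(m-\xi_jh)+B\Phi(k).
$$
The first two terms on the right are linear in $(m,h)$. They define a character $\chi_j$ of $\Lambda_j$, and hence a point $z_j\in Z_M$. Since $m/h-\xi_j=\lambda\sigma/\kappa_j^2$ and $H\lambda^3N/X^2=1$, the remainder $h(\phi-\phi_j)(m/h)$ is bounded in $C^3$ as a function of $k$. We absorb it into the amplitude. Up to acceptable errors,
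$$
S\ll N\rho^{-\frac12}\sum_j\big|\Theta\big(w_je(B\Phi)\big)(z_j)\big|,\eqno{(3.7)}
$$
with $w_j$ as in Theorem 2.

\medskip\noindent
{\it Spacing.} A matrix taking $\Lambda_j$ to $\Lambda_{j'}$ has the form $g_{j'}\big(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\big)g_j^{-1}$, with $\big(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\big)\in SL_2(\Z)$. It equals
$$
\begin{pmatrix}
(a-c\xi_{j'})\kappa_{j'}/\kappa_j&\ \kappa_j\kappa_{j'}\big(a\xi_j+b-\xi_{j'}(c\xi_j+d)\big)/\lambda\\[2pt]
c\lambda/(\kappa_j\kappa_{j'})&(c\xi_j+d)\kappa_j/\kappa_{j'}
\end{pmatrix}.
$$
So (2.1) forces $c\ll1/(B\lambda)=1/X$.

Suppose $X\ll1$. Then $c\ll1$, $d=-c\xi_j+O(1)$ and $a=c\xi_j+O(1)$. If $c\ne0$ these determine $b$, and if $c=0$ then $b\ll1$. For each of these $O(1)$ matrices, the upper right entry determines $\xi_{j'}$ up to $O(\lambda)$.

Suppose $X$ is large, so that we are in case (ii). Then $c=0$ and $a=d=1$, and so $\kappa_{j'}=\kappa_j+O(1/B)$. The lower bound on $|\phi'''|$ gives $\xi_{j'}-\xi_j\ll\lambda$, and then $b\ll\lambda$. The condition $H\ge T^2N^{-5}$ says exactly that $\lambda\le1$.

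In both cases the hypothesis of Theorem 2 holds.

\medskip\noindent
{\it The quantity $Q$.} Sort the parallel pairs by their primitive vector $(m_0,h_0)$. Each pair occurs for $O(1)$ values of $j$, so
$$
\sum_j\Pi_{C_1}(z_j)\ll\sum_{h_0\ll H}h_0X\,(H/h_0)^2\ll BM\log T.
$$
Put $u_j=\phi'(\xi_j)$. The points $p\in z_j^\sharp$ correspond to the points $(n,l)\in\Z^2$ through
$$
p\cdot g_j(m,h)=h\phi(\xi_j)+u_j(m-\xi_jh)-nm+lh.
$$
Comparing coefficients gives
$$
p_1=\frac{H\lambda}{\kappa_j}(u_j-n),\qquad \mu(p)=\kappa_jH\Big(l-f(u_j)-f'(u_j)(n-u_j)-\tfrac12f''(u_j)(n-u_j)^2\Big).
$$
If $|\sigma_p|\le C_1$, then $n-u_j\ll N/B$. Such an $n$ lies in $I$, because we discarded the end sectors. It occurs for $O(1)$ values of $j$, because the $u_j$ are spaced $\asymp N/B$ apart. The Taylor remainder of $f$ at $n$ is $O(TN^{-4}(N/B)^3)=O(1/H)$. Hence $|\mu(p)|\le D$ implies $l-f(n)\ll D/H$ for $D\ge1$, and (3.3) gives
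$$
\sum_j\mathcal N_{C_1}(z_j,D)\ll ADN/H.
$$
(For $D\gg H$ this is trivial.) Since $M^2N/(BH)=BM$, we conclude that $Q\ll ABM\log T$.

By Theorem 2, the sum in (3.7) is $O(A^{5/12}B^{13/12}M^{7/12}T^\ve)$. Now (3.4) follows from (3.5).
\end{proof}

\section{Integer points close to a curve and short intervals}

We first record the passage from exponential sums to counting.

\begin{lemma}
Let $T^{3/10}\le N\ll T^{1/2}$, and let $I$ be an interval of length $O(N)$. Let $f_t$, $0\le t\le1$, be real functions on $I$, continuously differentiable in $t$. Suppose that $\partial_tf_t$ has supremum and total variation $O(\delta)$ on $I$. Suppose also that, for some $K\ge1$, the sums {\rm(3.2)} formed with $f_t$ on any subinterval of $I$ satisfy
$$
S\ll KH^{\frac56}N^{\frac16}T^{\frac14}\qquad\big(1\le H\le NT^{-\frac3{10}+\ve}\big).\eqno{(4.1)}
$$
Then
$$
\sum_{n\in I}\big([f_1(n)]-[f_0(n)]\big)=\sum_{n\in I}\big(f_1(n)-f_0(n)\big)+O\Big(K\big(T^{\frac3{10}}+T^{\frac14}(\delta N)^{\frac16}\big)\Big).
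$$
\end{lemma}

\begin{proof}
Put $\eta=T^{3/10}/N$. Take an even, nonnegative $\varphi\in C_c^\infty(-1,1)$ with integral $1$. The convolution of $[u]$ with $\eta^{-1}\varphi(u/\eta)$ is
$$
V(u)=u-\frac12+\sum_{h\ne0}\frac{\widehat\varphi(\eta h)}{2\pi ih}e(hu),
$$
and $V(u-\eta)\le[u]\le V(u+\eta)$. It therefore suffices to treat
$$
\sum_{n\in I}\Big(V\big(f_1(n)\pm\eta\big)-V\big(f_0(n)\mp\eta\big)\Big).
$$
The linear part of $V$ gives the main term with an error $O(\eta N)$. Split the series smoothly into dyadic ranges $|h|\asymp H$. The ranges with $H>T^\ve/\eta$ are negligible.

By (4.1), each other range contributes $O(KT^{1/4}(N/H)^{1/6})$. Alternatively, write the difference of the two exponentials as
$$
2\pi ih\int_0^1\big(\partial_tf_t(n)\pm2\eta\big)\,e\big(hf_t(n)\pm(2t-1)\eta h\big)\,dt
$$
and sum by parts in $n$. This gives the same bound multiplied by $H(\delta+\eta)$. In both cases the factors depending on $\eta h$ are absorbed into $w$. Finally,
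$$
\sum_{H\text{ dyadic}}\min\{1,H(\delta+\eta)\}(N/H)^{\frac16}\ll\big((\delta+\eta)N\big)^{\frac16},
$$
and $T^{1/4}(\eta N)^{1/6}=T^{3/10}$.
\end{proof}

\noindent{\bf Proof of Theorem 5.}

Take $T=N^2$, and denote the left side of (0.3) by $\mathcal R(\beta,\delta)$. Let $A\ge1$ be the least number such that
$$
\mathcal R(\beta,\delta)\le A\delta N\qquad\text{for all }\beta\text{ and all }N^{-2/5}\le\delta\le1.
$$
It is finite, since $\mathcal R\ll N$. For $H\le NT^{-3/10+\ve}$, every function $f+\text{const}$ satisfies (3.3) with $O(T^\ve A)$ in place of $A$. Theorem 3(i) then gives (4.1) with $K=T^{2\ve}A^{5/12}$. Lemma 4, applied to $f_t=f-\beta-(1-t)\delta$, yields
$$
\mathcal R(\beta,\delta)=\delta|I|+O\Big(T^{2\ve}A^{\frac5{12}}\big(N^{\frac35}+\delta^{\frac16}N^{\frac23}\big)\Big)\qquad(0<\delta\le1).\eqno{(4.2)}
$$
For $\delta\ge N^{-2/5}$ the inner bracket is $O(\delta N)$. By the definition of $A$, it follows that $A\ll T^{2\ve}A^{5/12}$. Hence $A\ll T^{4\ve}$, and (4.2) becomes (0.3).\qed

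\medskip
\noindent{\bf Proof of Theorem 6.}

For $y\le x^{3/10}$, (0.1) follows from $d(n),r(n)\ll n^\ve$. For $y\ge x^{1/2}$ it follows from the classical bounds $\Delta(x),P(x)\ll x^{1/3+\ve}$. So let $x^{3/10}\le y\le x^{1/2}$.

\medskip\noindent
{\it The circle.} We prove more. Let $\Omega$ be a plane convex body with the origin in its interior and with $C^3$ boundary of positive curvature. Then, for large $R$ and $0<\delta\le1$,
$$
\#\big(\Z^2\cap((R+\delta)\Omega\setminus R\Omega)\big)=(2R\delta+\delta^2)|\Omega|+O\big(R^{\frac35+\ve}+\delta^{\frac16}R^{\frac23+\ve}\big).\eqno{(4.3)}
$$
Cut $\partial\Omega$ at the four points where the slope is $\pm1$. Apart from regions of bounded diameter, the annulus splits into four parts. After a symmetry of $\Z^2$, each part lies between the graphs of $f_0$ and $f_1$, where
$$
f_t(u)=(R+t\delta)F\big(u/(R+t\delta)\big)
$$
and $F$ is a fixed $C^3$ function with $F''\ne0$. Take $N=R$ and $T=R^2$. Theorem 5 gives (3.3) with $A\ll T^{2\ve}$ in the range of (4.1). Theorem 3(i) and Lemma 4 now give (4.3). For the disc, with $R=\sqrt x$ and $R+\delta=\sqrt{x+y}$, this is (0.1) for $P$.

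\medskip\noindent
{\it The hyperbola.} By symmetry in the two factors,
$$
\sum_{x<m\le x+y}d(m)=2\sum_{n\le\sqrt x}\Big(\Big[\frac{x+y}n\Big]-\Big[\frac xn\Big]\Big)+O(1).
$$
Also $2\sum_{n\le\sqrt x}y/n=y(\log x+2\gamma_0)+O(1)$, which is the increment of the main term up to $O(1)$. Removing the integer parts for $n\le x^{3/10}$ costs $O(x^{3/10})$.

Split the other $n$ into ranges $N<n\le2N$. On each we apply Lemma 4 with $T=x$, $f_t(n)=(x+ty)/n$ and $\delta=y/N$. It remains to verify (4.1) with $K=x^{O(\ve)}$.

Suppose first that $H\ge x^2N^{-5}$. If $\|f_t(n)\|\le\delta'\le\frac12$, then $n$ divides an integer within $2\delta'N$ of $x+ty$. The divisor bound thus gives (3.3) with $A\ll x^\ve$, and Theorem 3(ii) applies.

Suppose next that $H<x^2N^{-5}$. We use Bourgain's theorem that $(\frac{13}{84}+\ve,\frac{55}{84}+\ve)$ is an exponent pair \cite[Theorem 6]{B}. Put $Y=N/H$. Then $Y\ge x^{3/10-\ve}$ and $N^6<x^2Y$. For $h\asymp H$ and any interval $I'\subset(N,2N]$,
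$$
\sum_{n\in I'}e\big(hf_t(n)\big)\ll x^\ve\Big(\frac xY\Big)^{\frac{13}{84}}N^{\frac12}\ll x^{\frac9{28}+\ve}Y^{-\frac1{14}}=x^{\frac14+\ve}Y^{\frac16}\Big(\frac{x^{3/10}}Y\Big)^{\frac5{21}}\ll x^{\frac14+2\ve}Y^{\frac16}.
$$
Summing over $h$ gives (4.1). This proves (0.1) for $\Delta$.

Finally, (0.2) follows from (0.1), because $x^{1/4}y^{1/6}=y\,(x^{3/10}/y)^{5/6}$.\qed

\medskip\noindent
{\bf Remark.} The last case uses the full strength of the exponent $\frac{13}{84}$. At $Y=x^{3/10}$, Bourgain's bound suffices exactly for $N\le x^{23/60}$, and this is exactly where Theorem 3(ii) begins to apply.

\section{Further comments}

The estimate (4.3) uses no arithmetic property of the curve. Applied to an ellipse, it shows that Weyl's law on any flat two-dimensional torus holds in every frequency window $[R,R+R^{-2/5+\ve}]$.

For the full error terms the method gives less. Take $N\asymp T^{1/2}$ and write $Y=N/H$ again. The frequencies $h\asymp H$ contribute $O(T^{1/4+\ve}Y^{1/6})$ by Theorems 3 and 5. They also contribute $O((T/Y)^{1/2})$, by the second derivative test. The two bounds meet at $Y=T^{3/8}$, where both equal $T^{5/16}$. So for $P(x)$ itself our estimates give only the exponent $\frac5{16}$, which is weaker than the result of \cite{C-G-Z-Z}. The loss comes entirely from low frequencies. In an interval of length $y$ these are damped by a factor $y/Y$, and this is why the short interval problem reaches $\frac3{10}$.

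\end{document}
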